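\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\ep}{\epsilon}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\pa}{\partial}
\newcommand{\caA}{\mathcal A}
\newcommand{\caF}{\mathcal F}
\newcommand{\caG}{\mathcal G}
\newcommand{\caI}{\mathcal I}
\newcommand{\caN}{\mathcal N}
\newcommand{\caR}{\mathcal R}
\newcommand{\caY}{\mathcal Y}
\newcommand{\caZ}{\mathcal Z}
\newcommand{\se}{\mathsf e}
\newcommand{\sg}{\mathsf g}
\newcommand{\one}{\mathbf 1}

\title{Global solutions and explosion for coupled KPZ equations}
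\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove global well posedness of the coupled KPZ equation on the circle, for every nondegenerate noise covariance, when the nonlinearity is symmetrizable or lies in an explicit cone containing a neighbourhood of the decoupled one. No invariant measure or linearizing transformation is needed. We also exhibit nonlinearities for which every solution explodes almost surely.
\end{abstract}

\maketitle

\section{Introduction}

Subcritical stochastic PDEs with white noise forcing can now be solved for short times by several methods \cite{H,GIP,K,Du}. These methods treat the nonlinearity as a perturbation and stop when the solution becomes large. Whether the solution then explodes depends on the particular equation. We study this question for the coupled KPZ equation
\begin{equation}\label{kpz}
\pa_tu=\Delta u+Q(\pa_xu)+\sigma\Xi,\qquad Q_i(\xi)=(\xi,M^{(i)}\xi).
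\end{equation}
Here $u(t,x)\in\R^n$, $x$ lies on the circle, the $M^{(i)}$ are symmetric matrices, $\sigma$ is an invertible matrix and $\Xi$ is space time white noise. Such systems arise in fluctuating hydrodynamics \cite{Sp} and in the dynamics of directed lines \cite{EK}.

Kupiainen and Marcozzi \cite{KM} constructed the solution up to a random time for $n=3$, $\sigma=1$ and arbitrary $M$. They found that, unlike the scalar equation \cite{Hkpz}, the system in general needs a logarithmic counter term. Funaki and Hoshino \cite{FH} gave a local theory for all $n$ and $\sigma$, and two conditions for global existence. The first is the \emph{trilinear condition}: the tensor $M$ is totally symmetric in coordinates in which $\sigma=1$. White noise is then invariant for $\pa_xu$. This gives global existence for almost every initial condition and, by \cite{HM}, for every one; see \cite{FFSV} for a recent account. The second is that a linear change of variables decouples the nonlinearity, so that the Cole--Hopf transformation applies. For $n\ge2$ both conditions are destroyed by a generic perturbation of $M$, and both make the logarithmic counter term vanish. For scalar equations there are also pathwise global bounds \cite{GP,ZZZ,Ji,SS}.

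We prove global existence for two larger classes of nonlinearities, with no relation imposed between $M$ and $\sigma$. In the first, $M$ is totally symmetric with respect to \emph{some} inner product. This class contains the trilinear and the real Cole--Hopf cases. The second class is defined by inequalities. It has nonempty interior for every $n$ and contains all small perturbations of $n$ independent KPZ equations. On the other hand, we show that global existence for arbitrary $M$ is false.

As in \cite{K,KM}, we pass to an effective equation for a field with an ultraviolet cutoff. Our effective field is obtained by evolving $u$ for a short time with the \emph{deterministic} equation, and its equation follows from It\^o's formula, much as in the It\^o--Alekseev--Gr\"obner formula \cite{HHJM}. The cutoff is then made to follow the size of the solution. Solution dependent cutoffs were used by Hairer and Rosati \cite{HR} for the two dimensional Navier--Stokes equation. The main work here is to show that the dissipation pays for the growth of the cutoff.

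Section \ref{s:main} contains the statements. The effective equation is derived in Section \ref{s:eff} and estimated in Section \ref{s:pert}. Section \ref{s:rand} lists the bounds needed on the noise, and Section \ref{s:run} defines the cutoff. The two classes of nonlinearities are treated in Sections \ref{s:S} and \ref{s:D}, and the theorems are proved in Sections \ref{s:pf1} and \ref{s:pf2}. The noise bounds and two lemmas are proved in Section \ref{s:prob} and the appendices.

\section{The regularized equation and main results}\label{s:main}

Let $\T=\R/\mathbb Z$, $\pa=\pa_x$ and $P_t=e^{t\Delta}$, with kernel $H_t$. Let $B$ be the symmetric bilinear map with $B(\xi,\xi)=Q(\xi)$, and put $B_\xi=B(\xi,\cdot)$. Write $\Xi=dW/dt$, with $W$ a two sided cylindrical Wiener process on $L^2(\T,\R^n)$. Let $J$ be convolution with $\ep^{-1}\varrho(\cdot/\ep)$, where $\varrho$ is a smooth even probability density of compact support. The regularized equation is
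\begin{equation}\label{reg}
du^\ep=(\Delta u^\ep+Q(\pa u^\ep)-C_\ep)\,dt+\sigma J\,dW,\qquad u^\ep(0)=u_0 .
\end{equation}
Thus we mollify the noise as in \cite{FH}, whereas \cite{KM} cuts off the heat kernel. Let $X^\ep$ be the stationary solution of the linear equation with the zero Fourier mode removed.

We use the following local theory \cite[Theorems 1.1 and 2.1]{FH}. Let $0<\delta<\frac12$ and $u_0\in C^\delta$. There are constants $C_\ep\in\R^n$, a random time $T_*\in(0,\infty]$ and a process $u$, locally bounded in $C^\delta$ on $[0,T_*)$, such that for each $t>0$, as $\ep\to0$:
\begin{itemize}
\item[(L1)] $u^\ep\to u$ uniformly on $[0,t]\times\T$, in probability on $\{t<T_*\}$;
\item[(L2)] $\|u^\ep(t)-X^\ep(t)\|_{C^{2/3}}$ is bounded in probability on $\{t<T_*\}$;
\item[(L3)] if $T_*<\infty$, then $\sup_{t<T_*}\|u(t)\|_{C^\delta}=\infty$.
\end{itemize}
Property (L2) holds because all terms but the Gaussian one in the decomposition of \cite[Theorem 2.1]{FH} have regularity above $2/3$ at positive times.

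A linear change of coordinates $u\mapsto Au$ replaces $(Q,\sigma)$ by $(AQ(A^{-1}\cdot),A\sigma)$. We call $Q$ \emph{symmetrizable} if, after such a change,
\begin{equation}\tag{S}\label{S}
(B(\xi,\xi'),\xi'')\quad\text{is symmetric in }\xi,\xi',\xi''\in\R^n .
\end{equation}
We call $Q$ \emph{dominated} if, after such a change, there are $\kappa,c>0$ with
\begin{equation}\tag{D}\label{D}
Q_i(\xi)\le\kappa\xi_i^2\quad(1\le i\le n),\qquad \sum_{i=1}^nQ_i(\xi)\ge c|\xi|^2 .
\end{equation}

\begin{theorem}\label{t:global}
Let $Q$ be symmetrizable or dominated. Then for every invertible $\sigma$ and every $u_0\in C^\delta$ we have $T_*=\infty$ almost surely. In particular $u^\ep\to u$ in probability, locally uniformly on $[0,\infty)\times\T$.
\end{theorem}

\begin{theorem}\label{t:blow}
Suppose that $\chi(Q(\xi))=\chi(\xi)^2$ for a real linear map $\chi$ from $\R^n$ onto $\C$. Then for every invertible $\sigma$ there are $C,c>0$ such that $\bbP(T_*>t)\le Ce^{-ct}$ for all $t$ and all $u_0\in C^\delta$.
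\end{theorem}

By conditioning, both theorems apply to the Gaussian initial condition of \cite{KM}.

\begin{remark}
For $n=2$, $Q$ is symmetrizable whenever $B_\xi$ has distinct real eigenvalues for all $\xi\neq0$ \cite{ScSh}. The Erta\c s--Kardar nonlinearity $Q=(a\xi_1^2+b\xi_2^2,\,2c\xi_1\xi_2)$ is symmetrizable whenever $bc>0$. In this region, with $\sigma=1$, the trilinear case is $b=c$ and the Cole--Hopf case is $a=c$. The logarithmic counter term of \cite{KM} is proportional to $b(b-c)(a-c)$, so it is present in the rest of the region. For $a=c$ and $ab<0$, Theorem \ref{t:blow} applies with $\chi=a\xi_1+i\sqrt{-ab}\,\xi_2$.
\end{remark}

\begin{remark}
Condition \eqref{D} holds if $\sum_iQ_i$ is positive definite and each $Q_i$ is negative definite on $\{\xi_i=0\}$. This is an open condition. The decoupled nonlinearity $Q_i=\xi_i^2$ satisfies it in the coordinates $\xi_i-\frac1{2n}\sum_j\xi_j$, where its components are $\xi_i^2-\frac1{2n}|\xi|^2$. A dominated $Q$ need not be symmetrizable. An example is $Q=(\xi_1^2+\xi_1\xi_2-\frac18\xi_2^2,\ \xi_2^2-\xi_1\xi_2-\frac18\xi_1^2)$, for which $B_{(1,3)}$ has nonreal eigenvalues. Related one sided conditions are known for parabolic systems without singular noise and for quadratic BSDEs \cite{BF,XZ}.
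\end{remark}

\begin{remark}
The Cole--Hopf condition in \cite[Section 1.3]{FH} allows complex changes of variables. Theorem \ref{t:blow} shows that it gives global existence only for real ones. The deterministic counterpart of this explosion was studied in \cite{PS}. We do not obtain a full classification: some $Q$ are covered by neither theorem. We also make no claim about bounds uniform in time.
\end{remark}

\section{Effective equation}\label{s:eff}

We drop the superscript $\ep$ and write $u=X+v$. Constants $C,c>0$ depend only on $Q$ and $\sigma$ unless indicated; they never depend on $\ep$. The operator norm on $L^2(\T,\R^n)$ is denoted by $\|\cdot\|$. For $0<\theta<1$ and $0<\tau\le1$ let
\[
N^\theta_\tau(h)=\sup_{0<s\le\tau}(\tau/s)^{\theta/2}s^{1/2}\|\pa P_sh\|_\infty .
\]
This is the H\"older seminorm of $h$ on scales below $\sqrt\tau$, measured in units of $\sqrt\tau$. It increases with $\theta$, and $N_1^\theta$ is equivalent to the usual $C^\theta$ seminorm. For $\tau\le\tau'$,
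\begin{equation}\label{N}
\begin{gathered}
N^\theta_\tau\le(\tau/\tau')^{\theta/2}N^\theta_{\tau'},\qquad N^\theta_{\tau'}\le(\tau'/\tau)^{1/2}N^\theta_\tau,\\
N^\theta_\tau(P_th)\le N^\theta_\tau(h)\le\tau^{1/2}\|\pa h\|_\infty .
\end{gathered}
\end{equation}
We fix $\alpha=\frac25$ and $\beta=\frac23$. Up to a function of $t$ alone, $v$ solves a classical semilinear equation. It therefore exists and is smooth in $x$ as long as $N_1^\beta(v)$ is bounded. We set $N_1^\beta(v)=\infty$ after a possible explosion. Theorem \ref{t:global} will follow from the next bound, whose point is that $C_*$ does not depend on $R_0$.

\begin{proposition}\label{p:apriori}
Assume \eqref{S} or \eqref{D}. There is $C_*$ with the following property. For all $R_0<\infty$ and $0<T\le\frac12$ there is $R<\infty$ such that
\[
\bbP\Big(\sup_{t\le T}N_1^\beta(v(t))>R\Big)\le C_*T^2
\]
for all $\ep$ and all smooth $v(0)$, measurable at time $0$, with $N_1^\beta(v(0))\le R_0$.
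\end{proposition}

Let $\Phi_s$ be the flow of $\pa_s\phi=\Delta\phi+Q(\pa\phi)$. The map $(s,h)\mapsto\Phi_sh$ is smooth from its open domain in $(0,\infty)\times H^2(\T)$ to every Sobolev space. With $(e_i)$ an orthonormal basis of $L^2(\T,\R^n)$, put
\[
S_s(h)=D\Phi_s(h),\qquad F_s(h)=\tfrac12\sum_iD^2\Phi_s(h)(\sigma Je_i,\sigma Je_i).
\]
A flow preserves its own vector field, so $S_s(h)(\Delta h+Q(\pa h))=\pa_s\Phi_sh$. Also $S_s(h)$ fixes constants. Let $\tau(t)>0$ be adapted and Lipschitz. By It\^o's formula, as long as $\varphi(t)=\Phi_{\tau(t)}u(t)$ is defined,
\begin{equation}\label{ito}
d\varphi=(1+\dot\tau)(\Delta\varphi+Q(\pa\varphi))\,dt+(F_\tau(u)-C_\ep)\,dt+S_\tau(u)\sigma J\,dW .
\end{equation}
This is the effective equation. It has the original nonlinearity, and its noise is smooth on the scale $\sqrt\tau$. The divergences are all in $F_\tau$, and we show next that they reduce to a constant $c_\ep$. Changing $C_\ep$ adds a function of $t$ to $u$, so in proving Proposition \ref{p:apriori} we take $C_\ep=c_\ep$.

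\section{Perturbative contributions}\label{s:pert}

\subsection{The flow}
Let $\omega_s=N_s^\alpha(h)$. The function $w(s)=\pa\Phi_sh$ and the operator $K(s)=\pa S_s(h)$ solve
\begin{align*}
w(s)&=\pa P_sh+\int_0^s\pa P_{s-r}Q(w(r))\,dr,\\
K(s)&=\pa P_s+2\int_0^s\pa P_{s-r}B_{w(r)}K(r)\,dr .
\end{align*}
Iteration gives series $w=\sum_{j\ge1}w_j$ and $K=\sum_{j\ge0}K_j$ whose terms are $j$-linear in $h$. We have $|\pa H_s|\le Cs^{-1/2}H_{2s}$ and, by \eqref{N},
\begin{equation}\label{beta}
\int_0^s(s-r)^{-1/2}r^{-1}\omega_r\,dr\le Cs^{-1/2}\omega_s .
\end{equation}
Induction and the semigroup property then give
\begin{equation}\label{series}
\|w_j(s)\|_\infty\le s^{-1/2}(C\omega_s)^j,\quad |K_j(s)(x,y)|\le Cs^{-1/2}(C\omega_s)^jH_{2s}(x-y).
\end{equation}
The same bounds hold with $j$ different arguments and the product of their seminorms. Hence there is $\eta_0\in(0,1)$ such that $\Phi_sh$ is defined when $\omega_s<3\eta_0$, and then by Duhamel's formula
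\begin{equation}\label{flow}
\begin{gathered}
\|\pa\Phi_sh\|_\infty\le Cs^{-1/2}\omega_s,\qquad\|\Phi_sh-P_sh\|_\infty\le C\omega_s^2,\\
\|S_s-P_s\|\le C\omega_s,\qquad\|\pa S_s\|\le Cs^{-1/2}.
\end{gathered}
\end{equation}

\subsection{The It\^o correction}
Differentiating the flow twice in $h$ gives $F_0=0$ and
\[
(\pa_s-\Delta)F_s=2B(w,\pa F_s)+q,\qquad q(s)=\sum_iQ(K(s)\sigma Je_i).
\]
Expand $q=\sum_{j\geq0}q_j$ in powers of $h$. Since $\|J\|\le1$ and $\|H_{2s}\|_2^2\le Cs^{-1/2}$, \eqref{series} yields
\[
\|q_j(s)\|_\infty\le Cs^{-3/2}(C\omega_s)^j .
\]
As $3\alpha>1$, this is integrable at $s=0$ for $j\ge3$. Three terms remain.

The term $q_0$ is constant in $x$. We put $F^{(0)}_s=\int_0^sq_0(r)\,dr$.

Summing over $i$ in $q_1$ shows that, up to a constant matrix factor,
\[
q_1(s)=\int_0^s\Gamma_{s,r}*w_1(r)\,dr,\qquad\Gamma_{s,r}=\pa H_{s-r}\cdot J^2\pa^2H_{s+r}.
\]
The kernel $\Gamma_{s,r}$ is odd and $\int|x\,\Gamma_{s,r}(x)|\,dx\le Cs^{-3/2}$. It thus has a periodic primitive with $L^1$ norm at most $Cs^{-3/2}$. Hence $q_1=\pa\tilde q_1$ with $\|\tilde q_1(s)\|_\infty\le Cs^{-1}\omega_s$, and $F^{(1)}_s=\int_0^sP_{s-r}q_1(r)\,dr$ satisfies
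\begin{equation}\label{F1}
\|F^{(1)}_s\|_\infty+s^{1/2}\|\pa F^{(1)}_s\|_\infty\le Cs^{-1/2}\omega_s .
\end{equation}
Here we used the bound on $\tilde q_1$ for $r\le s/2$ and the bound on $q_1$ for $r>s/2$.

The second order source is $b_s[h,h]=q_2(s)+2B(w_1(s),\pa F_s^{(1)})$. The symmetric bilinear map $b_s$ commutes with translations, and
\begin{equation}\label{b}
\|b_s[h,h']\|_\infty\le Cs^{-3/2}N_s^\alpha(h)N_s^\alpha(h').
\end{equation}
Only its value at $(X,X)$ needs a probabilistic estimate. Define
\begin{gather*}
\mathfrak z_r(t)=b_r[X(t),X(t)]-\E\, b_r[X(t),X(t)],\qquad\Theta_s(t)=\int_0^sP_{s-r}\mathfrak z_r(t)\,dr,\\
\caR(t)=N_1^\alpha(X(t))+\sup_{s\le1}\big(s^{1/10}\|\Theta_s(t)\|_\infty+s^{3/5}\|\pa\Theta_s(t)\|_\infty\big)^{1/2},\\
c_\ep=\int_0^1\big(q_0(r)+\E\, b_r[X,X]\big)\,dr .
\end{gather*}
The expectation does not depend on $(t,x)$, and the integrals converge for fixed $\ep$. We call a time $t$ \emph{$\tau$-good} if
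\[
N_\tau^\beta(v(t))\le\eta_0\quad\text{and}\quad\tau^{\alpha/2}\caR(t)\le\eta_0 .
\]
Such a time is $s$-good for all $s\le\tau$, and $N_\tau^\alpha(u(t))\le2\eta_0$.

\begin{lemma}\label{l:F}
If $\eta_0$ is small enough, then $\|F_\tau(u(t))-c_\ep\|_\infty\le C\tau^{-1/2}$ at every $\tau$-good time.
\end{lemma}

\begin{proof}
For $s\le\tau$ we have $N_s^\alpha(X)\le\eta_0(s/\tau)^{1/5}$ and $N_s^\alpha(v)\le\eta_0(s/\tau)^{1/3}$. By \eqref{b},
\[
\|2b_s[X,v]+b_s[v,v]\|_\infty\le Cs^{-3/2}(s/\tau)^{8/15},
\]
which is integrable at $0$. Also $\|\pa^i\Theta_s\|_\infty\le s^{-(1+i)/2}(s/\tau)^{2/5}$ for $i=0,1$. Hence $F_s^{(2)}=\int_0^sP_{s-r}b_r[u,u]\,dr$ satisfies
\[
\|\pa F_s^{(2)}\|_\infty\le Cs^{-1}(s/\tau)^{2/5},\qquad\|F^{(0)}_\tau+F_\tau^{(2)}-c_\ep\|_\infty\le C\tau^{-1/2}.
\]
For the second bound we used that the integrand defining $c_\ep$ is at most $Cr^{-3/2}$. The remainder $F^{(3)}=F-F^{(0)}-F^{(1)}-F^{(2)}$ solves
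\[
(\pa_s-\Delta)F^{(3)}=2B(w,\pa F^{(3)})+\Big[\sum_{j\ge3}q_j+2B(w-w_1,\pa F^{(1)})+2B(w,\pa F^{(2)})\Big].
\]
The bracket is bounded by $Cs^{-3/2}(s/\tau)^{3/5}$. Let $m=\sup_{s\le\tau}s(\tau/s)^{3/5}\|\pa F_s^{(3)}\|_\infty$, which is finite for fixed $\ep$. Duhamel's formula gives $m\le C+C\eta_0m$. So $m\le C$ for small $\eta_0$, and then $\|F_\tau^{(3)}\|_\infty\le C\tau^{-1/2}$. Together with \eqref{F1} this proves the lemma.
\end{proof}

\section{Random fields}\label{s:rand}

For an adapted operator valued process $\Sigma$ put $\caI[\Sigma](t)=\int_0^tP_{t-t'}\Sigma(t')\,dW(t')$, extended by $0$ to $t<0$. Let $|\cdot|_\theta$ be the $\theta$-H\"older norm on $[0,1]\times\T$ for the distance $|t-t'|^{1/2}+|x-x'|$. If $\|\Sigma(t)\|\le1$ for all $t$, then
\begin{equation}\label{conv}
\E\,|\caI[\Sigma]|_\theta^p\le C_{p,\theta}\qquad(\theta<\tfrac12,\ p<\infty).
\end{equation}
Indeed, the Burkholder--Davis--Gundy inequality bounds the moments of increments by those for $\Sigma=1$, up to a constant, and Kolmogorov's criterion applies.

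Let $L$ be a large power of $2$ and $\tau_0=L^{-2}$. We write $o(1)$ for a deterministic quantity that tends to $0$ as $L\to\infty$ with $R_0$ fixed, uniformly in all other parameters. \emph{With high probability} means with probability $1-o(1)$. For dyadic $s\le\tau\le\tau_0$ let
\[
I_{s,\tau}=\pa P_s\,\caI\big[\one_{\{t\text{ is $\tau$-good}\}}(S_s(u(t))-P_s)\sigma J\big].
\]
Let $\zeta_0$ be the infimum of the times $t\le1$ at which one of the bounds
\begin{equation}\label{event}
\caR(t)\le L^{1/5},\qquad\|I_{s,\tau}(t)\|_\infty\le s^{-1/3}(s/\tau)^{1/5}
\end{equation}
fails, with $\zeta_0=1$ if there is no such time. The first bound gives $\tau^{\alpha/2}\caR(t)\le L^{-1/5}$ for $\tau\le\tau_0$. The following is proved in Section \ref{s:prob}.

\begin{proposition}\label{p:noise}
All moments of $\sup_{t\le1}\caR(t)$ are bounded uniformly in $\ep$. With high probability $\zeta_0=1$.
\end{proposition}

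\section{The running cutoff}\label{s:run}

In this section $N_\tau=N_\tau^\beta$. The next lemma says that $v$ follows the heat flow for a time of order $\tau$ if it is small on the scale $\sqrt\tau$. It is proved in Appendix \ref{a:pers}.

\begin{lemma}\label{l:pers}
Let $2\eta\le\eta_0$ and let $\tau\le\tau_0$ be dyadic. Suppose $0\le t'<t''\le\zeta_0$, $t''-t'\le4\tau$ and $N_\tau(v)\le2\eta$ on $[t',t'']$. Then
\[
N_\tau\big(v(t'')-P_{t''-t'}v(t')\big)\le C\eta^2+o(1).
\]
\end{lemma}

We fix a small $\eta$, so that this error is at most $\eta/100$ for large $L$. Put $t_0=0$, $t_{j+1}=t_j+4\tau_j$ and
\[
\tau_{j+1}=\begin{cases}\tau_j/2&\text{if }N_{\tau_j}(v(t_j))>\eta/2\quad\text{(a halving step)},\\ \min(2\tau_j,\tau_0)&\text{otherwise.}\end{cases}
\]
Let $\tau(t)$ interpolate linearly between the values $\tau(t_j)=\tau_j$. It is adapted, and $-\frac18\le\dot\tau\le\frac14$. Given $\bar\La>L$, we run this construction up to the stopping time
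\[
\zeta_1=T\wedge\zeta_0\wedge\inf\{t:\tau(t)\le\bar\La^{-2}\},
\]
and keep $\tau$ constant afterwards. Pathwise statements below refer to the event $\{\zeta_0>0\}$.

We claim that up to time $\zeta_1$
\begin{equation}\label{small}
N_{\tau_j}(v(t_j))\le\eta,\qquad N_{\tau_j}(v(t))\le N_{\tau_j}(v(t_j))+\eta/100\quad(t_j\le t\le t_{j+1}).
\end{equation}
Initially $N_{\tau_0}(v(0))\le R_0L^{-\beta}<\eta/2$. The first bound implies the second by Lemma \ref{l:pers} and continuity in $t$. The second implies the first for $j+1$ by \eqref{N}, since $1.01\cdot2^{-1/3}<1$ and $0.51\sqrt2<1$. This proves \eqref{small}. In particular $u$ exists on $[0,\zeta_1]$, and each $t\le\zeta_1$ is $\tau(t)$-good.

We now take $t+\tau(t)-\tau_0$ as a new time variable, and let $\zeta\le2T$ be the image of $\zeta_1$. By L\'evy's theorem, $\int(1+\dot\tau)^{1/2}dW$ becomes a cylindrical Wiener process for the time changed filtration. In the statement of the next proposition, in Sections \ref{s:S} and \ref{s:D} and in Appendix \ref{a:Z}, the letters $t$ and $W$ refer to the new time and this process.

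\begin{proposition}\label{p:eff}
On $[0,\zeta]$ the adapted processes $\varphi=\Phi_\tau u$ and $\La=\tau^{-1/2}$ have the following properties.

\noindent{\rm(a)} $d\varphi=(\Delta\varphi+Q(\pa\varphi)+f)\,dt+\Sigma\,dW$, where $\|\pa\varphi(0)\|_\infty=o(1)L$ and
\[
\|\pa\varphi\|_\infty+\|f\|_\infty+\La\|\Sigma\|+\|\pa\Sigma\|\le C\La .
\]

\noindent{\rm(b)} $\La(0)=L\le\La\le\bar\La$ and $|\frac d{dt}\La^{-2}|\le\frac15$.

\noindent{\rm(c)} There is a random set $\caA\subset[0,\zeta]$ on which $\|\pa P_{1/(2\La^2)}\varphi\|_\infty\ge c\La$, such that $\sup_{[0,\zeta]}\La\le C\max(L,\sup_\caA\La)$ and
\[
\int_0^t\La^p\le CL^pt+C\int_{\caA\cap[0,t]}\La^p\qquad(t\le\zeta,\ 1\le p\le4).
\]
\end{proposition}

\begin{proof}
Part (a) follows from \eqref{ito}, \eqref{flow} and Lemma \ref{l:F}, and (b) from the definitions. The time change has bounded distortion, so we may prove (c) in the original time.

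Let $j$ be a halving step with $t_j\le\zeta_1$. Then $j\ge1$. Put $s=\tau_{j-1}$ and take $t\in\caA_j:=[t_{j-1},t_{j-1}+s]$. By \eqref{N} and Lemma \ref{l:pers},
\[
\eta/2<\sqrt2\,N_s(v(t_j))\le\sqrt2\,\big(s^{1/2}\|\pa P_{t_j-t}v(t)\|_\infty+\eta/100\big).
\]
Since $t_j-t\ge3s\ge s+\tau(t)$, we get $s^{1/2}\|\pa P_sP_{\tau(t)}v(t)\|_\infty\ge\eta/3$. Now $P_\tau v=\varphi-(\Phi_\tau u-P_\tau u)-P_\tau X$. By \eqref{flow} and \eqref{event}, the last two terms contribute at most $C\eta^2+o(1)$. Thus $s^{1/2}\|\pa P_s\varphi(t)\|_\infty\ge\eta/4$, if $\eta$ was chosen small. As $s/2\le\tau(t)\le2s$, this is the required lower bound on $\caA=\bigcup_j\caA_j$.

Steps with $\tau_j=\tau_0$ contribute at most $CL^pt$ to $\int_0^t\La^p$. Any other step contributes at most $C\tau_j^{1-p/2}$. For a halving step this is at most $C\int_{\caA_j}\La^p$, and the intervals $\caA_j\subset[0,t_j]$ are disjoint. Each remaining step doubles some $\tau_j<\tau_0$. We match it with the last earlier halving step from $2\tau_j$ to $\tau_j$. This matching is injective, which gives the integral bound. The bound on $\sup\La$ holds because each value $\tau_j<\tau_0$ is first reached by a halving step.
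\end{proof}

If $\zeta_0=1$ and $\La<\bar\La$ on $[0,\zeta]$, then $\zeta_1=T$, and $N_1^\beta(v)\le\bar\La$ on $[0,T]$ by \eqref{N}. So Proposition \ref{p:apriori} follows, by taking $L$ large, once we find $\bar\La=\bar\La(L)$ with
\begin{equation}\label{goal}
\bbP\Big(\sup_{[0,\zeta]}\La=\bar\La\Big)\le CT^2+o(1).
\end{equation}
For $t>\zeta$ we set $\varphi=0$, $\Sigma=0$ and $\La=L$.

\section{Symmetrizable couplings}\label{s:S}

Assume \eqref{S} and take $\bar\La=L^3$. The nonlinearity then conserves $\|\pa\varphi\|_2^2$. However, the noise feeds this quantity at the rate $\La^3$, and we can only afford $\La^2$. We therefore subtract the response to the noise, computed with a skew version of the linearized equation.

Let $k$ run over $1,2,4,\dots$. Let $\pi_k$ and $\tilde\pi_k$ multiply the $l$-th Fourier mode by $\psi(l/k)$ and $\tilde\psi(l/k)$. Here $\psi,\tilde\psi$ are smooth, real and even, $\sum_k\psi(l/k)=1$ for $l\ne0$, $\tilde\psi=1$ on the support of $\psi$, and $\tilde\psi$ is supported in $\{\frac14\le|\cdot|\le4\}$. By \eqref{S} the matrices $B_\xi$ are symmetric, so
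\[
A=B_{\pa\varphi}\,\pa+\pa\,B_{\pa\varphi}
\]
is skew on $L^2$. With $\gamma=L^{1/8}\La$, let $Z_k$ solve the finite dimensional linear equation
\begin{equation}\label{Z}
dZ_k=(\Delta+\tilde\pi_kA\tilde\pi_k-\gamma)Z_k\,dt+\tilde\pi_k\Sigma\,dW,\qquad Z_k(0)=0 .
\end{equation}
Put
\[
Y=\sum_k\pi_kZ_k,\qquad\caZ=\sum_kk\|Z_k\|_4,\qquad\La_*(t)^2=\sup_{0\le s<t}\frac1{t-s}\int_s^t\La^2 .
\]
The next lemma is proved in Appendix \ref{a:Z}.

\begin{lemma}\label{l:Z}
{\rm(a)} With high probability, $\sum_k\|Z_k\|_\infty\le o(1)$ and $\|Y\|_2\le L^{-1/8}$ for all $t\le1$.

\noindent{\rm(b)} $\caZ^4\le16L^{-2}\La_*^4+L^2\caN$, where $\caN\geq0$ and $\sup_{t\le1}\E\,\caN(t)^2\le C$.
\end{lemma}

Let $g=\varphi-Y$, $w=\pa g$ and $z_k=\tilde\pi_kZ_k$. We have $Q(\pa\varphi)=Q(w)+2B(\pa\varphi,\pa Y)-Q(\pa Y)$. Hence on $[0,\zeta]$, up to terms constant in $x$,
\begin{gather*}
\pa_tg=\Delta g+Q(w)+\caG,\\
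\caG=f+\gamma Y-Q(\pa Y)-\sum_k\big([\pi_k,B_{\pa\varphi}]\pa z_k+[\pa\pi_k,B_{\pa\varphi}]z_k\big).
\end{gather*}
In the commutators we split $\pa\varphi=w+\pa Y$. The part with $w$ has $L^2$ norm at most $C\|\pa w\|_2\|Z_k\|_\infty$, by $\|w-w(\cdot-y)\|_2\le|y|\|\pa w\|_2$ and Bernstein's inequality. The part with $\pa Y$ has norm at most $C\|\pa Y\|_4\,k\|Z_k\|_4$, and $\|\pa Y\|_4\le C\caZ$. Write $E=\|w\|_2^2$ and $D=\|\pa w\|_2^2$. On the event of Lemma \ref{l:Z}(a) we obtain
\[
\|\caG\|_2\le o(1)D^{1/2}+C\caZ^2+C\La .
\]
By \eqref{S}, $\int(\pa w,Q(w))\,dx=\frac13\int\pa(w,Q(w))\,dx=0$. Therefore
\begin{equation}\label{energy}
\dot E\le-D+C\caZ^4+C\La^2\le-D+CL^{-2}(\La_*^4+\La^4)+CL^2\caN .
\end{equation}

The maximal theorem gives $\int_0^t\La_*^4\le C\int_0^t\La^4$. Since $\|Y\|_\infty\le o(1)$, Proposition \ref{p:eff}(c) shows that $\|w\|_\infty\ge c\La$ on $\caA$. As $w$ has mean zero, $\|w\|_\infty^4\le CED$. Thus
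\begin{equation}\label{La4}
\int_0^t\La^4\le CL^4t+C\int_0^tED .
\end{equation}
Inserting this in \eqref{energy}, we find a constant $C_0$ such that for $t\le\zeta$
\[
E(t)+\int_0^tD\le o(1)L^2+C_0L^2\int_0^{2T}(1+\caN)+C_0L^{-2}\int_0^tED .
\]
By Lemma \ref{l:Z}(b) and Chebyshev's inequality, $\int_0^{2T}(1+\caN)\le(2C_0)^{-2}$ outside an event of probability $CT^2$. In that case, as long as $E\le L^2/(2C_0)$, we have
\[
E(t)+\frac12\int_0^tD\le\frac{L^2}{3C_0}.
\]
By continuity this holds on all of $[0,\zeta]$, and \eqref{La4} gives $\int_0^\zeta\La^4\le CL^4$. Finally $|\frac d{dt}\La^2|\le\La^4$ by Proposition \ref{p:eff}(b), so $\La\le CL^2<\bar\La$. This proves \eqref{goal} under \eqref{S}.

\section{Dominated couplings}\label{s:D}

Assume \eqref{D}. There is now no conserved energy. We use scalar comparison arguments to get a bound on $\La$ that does not depend on $\bar\La$.

\subsection{Removing the noise}
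Let $\vartheta\in(0,1)$ be a constant to be fixed below, and let $Y=\caI[\Sigma]$. With high probability,
\begin{equation}\label{dY}
\|\pa Y(t)\|_\infty\le\La(t)^{1/2+\vartheta/8}\qquad(t\le\zeta).
\end{equation}
To see this, put $Y_\la=\caI[\la^{-1}\one_{\{\La\le2\la\}}\pa\Sigma]$ for dyadic $\la\ge L$. If $\la/2<\La(t)\le\la$, then $\La\le2\la$ between the times $t-\la^{-2}$ and $t$. Hence
\[
\pa Y(t)=\pa P_{\la^{-2}}Y(t-\la^{-2})+\la\big(Y_\la(t)-P_{\la^{-2}}Y_\la(t-\la^{-2})\big),
\]
which is bounded by $C\la^{1-\theta}(|Y|_\theta+|Y_\la|_\theta)$. Take $\theta=\frac12-\frac\vartheta{20}$. By \eqref{conv}, with high probability $|Y|_\theta+|Y_\la|_\theta\le\la^{\vartheta/20}$ for all $\la$. This gives \eqref{dY}.

We work on this event. Let $g=\varphi-Y$, $g_0=-\sum_{i=1}^ng_i$ and $\caY=\La^{1+\vartheta/3}\one_{[0,\zeta]}$. After doubling $\kappa$ and halving $c$, \eqref{D} gives for large $L$, on $[0,\zeta]$,
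\begin{equation}\label{sub}
\begin{aligned}
(\pa_t-\Delta)g_i&\le\kappa(\pa g_i)^2+\caY\qquad(0\le i\le n),\\
(\pa_t-\Delta)g_0&\le-c|\pa g|^2+\caY .
\end{aligned}
\end{equation}

\subsection{Higher integrability}
Let $\sg=|\pa g|\one_{[0,\zeta]}$. Let $M_t$ and $M_x$ be the uncentered maximal operators in time and in space. Let $M_d$ be the maximal operator over the dyadic parabolic cubes in $[0,1)\times\T$. We claim that
\begin{equation}\label{RH}
M_d(\sg^2)\le C\big((M_tM_x\sg)^2+L^2+M_t\caY\big),
\end{equation}
with $C$ independent of $\vartheta$.

Let $(t,x)$ lie in a cube $\mathfrak c$ of width $r$ with time interval $[t_-,t_-+r^2)$, where $t_-<\zeta$. Put $t_+=t_-+2r^2$ and
\[
\caF(s)=\sum_{i=1}^n\Big(\kappa^{-1}\log P_{t_+-s}e^{\kappa g_i(s)}-P_{t_+-s}g_i(s)\Big)(x).
\]
Then $\caF\ge0$ by Jensen's inequality, and $\dot\caF\le-cP_{t_+-s}\sg^2(x)+C\caY$ on $[0,\zeta]$ by \eqref{sub}. So for $0\le s\le t_-$,
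\[
\frac cr\int_{\mathfrak c}\sg^2\le\caF(s)+C\int_s^{t_+}\caY .
\]
Let $m=M_x\sg(s,x)$, so that $|g(s,x+y)-g(s,x)|\le m|y|$ for $y\in\R$. If $s\ge t_--r^2$, then under the heat kernel measure $g_i(s)$ minus its mean is sub-Gaussian with parameter $Cmr$. Hence $\caF(s)\le Cm^2r^2$. If $t_-=0$, we take $s=0$, where $m\le L$. Otherwise $t_-\ge r^2$, and we can choose $s\in[t_--r^2,t_-]$ with $m\le CM_tM_x\sg(t,x)$. Dividing by $r^2$ proves \eqref{RH}.

We now use Gehring's argument \cite{Ge}. Let $a=\iint\sg^2$. The case $r=1$ above gives $a\le C(L^2+\int\caY)$. For $\la\ge a$ the Calder\'on--Zygmund decomposition gives
\[
\iint_{\{\sg^2>\la\}}\sg^2\le8\la\,|\{M_d(\sg^2)>\la\}| .
\]
Multiply by $\vartheta\la^{\vartheta-1}$ and integrate over $\la\ge a$. Using \eqref{RH} and the maximal theorem,
\begin{align*}
\iint\sg^{2+2\vartheta}&\le a^{1+\vartheta}+8\vartheta\iint M_d(\sg^2)^{1+\vartheta}\\
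&\le C\vartheta\iint\sg^{2+2\vartheta}+CL^4+C_\vartheta\int\caY^{1+\vartheta}.
\end{align*}
We fix $\vartheta$ with $C\vartheta\le\frac12$. Since $\sg$ is bounded, the first term can then be absorbed.

On $\caA$, Proposition \ref{p:eff}(c) and \eqref{dY} give
\[
c\La\le\|P_{1/(2\La^2)}\pa g\|_\infty\le C\La^{1/(2+2\vartheta)}\|\sg\|_{2+2\vartheta}.
\]
Also $\caY^{1+\vartheta}\le L^{-\vartheta/3}\La^{1+2\vartheta}$. Using Proposition \ref{p:eff}(c) again,
\[
\int_0^\zeta\La^{1+2\vartheta}\le CL^3+C\iint\sg^{2+2\vartheta}\le CL^4+o(1)\int_0^\zeta\La^{1+2\vartheta}.
\]
We conclude that $\int\caY^{1+\vartheta}\le CL^4$.

\subsection{A modulus of continuity}
Fix $t\in[L^{-2},\zeta]$ and $x$. For $r\le1/L$ let
\[
\mathcal C_r=[t-r^2,t]\times[x-r,x+r],\qquad\Omega(r)=\sum_{i=0}^n\sup_{\mathcal C_r}g_i .
\]
Since $\sum_{i=0}^ng_i=0$, the nonnegative functions $\sup_{\mathcal C_r}g_i-g_i$ add up to $\Omega(r)$ at each point of $\mathcal C_r$. In particular $\Omega(r)$ bounds the oscillation of each $g_i$. By \eqref{sub} and the maximum principle, $\sup g_i\le\sup g_i(0)+\int\caY$. Hence both $\Omega(r)$ and the oscillation of $g$ on $[0,\zeta]\times\T$ are at most $CL^4$.

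For some $i$, we have $\sup_{\mathcal C_r}g_i-g_i\ge\Omega(r)/(n+1)$ on a fraction at least $1/(n+1)$ of the segment $\{t-r^2\}\times[x-r/2,x+r/2]$. The function $U=1-\exp(\kappa(g_i-\sup_{\mathcal C_r}g_i))$ is nonnegative on $\mathcal C_r$ and satisfies $(\pa_t-\Delta)U\ge-\kappa\caY$. The Dirichlet heat kernel of $[x-r,x+r]$ from that segment to $\mathcal C_{r/2}$ is at least $c/r$. Therefore
\[
U\ge c\min(1,\Omega(r))-\kappa\int_{t-r^2}^t\caY\qquad\text{on }\mathcal C_{r/2}.
\]
Since $U\le\kappa(\sup_{\mathcal C_r}g_i-g_i)$, H\"older's inequality gives
\[
\Omega(r/2)\le\Omega(r)-c\min(1,\Omega(r))+CL^4r^\vartheta .
\]
Iterating from $r=1/L$, we see that $g(t)$ has a bounded modulus of continuity $\varpi_L$ which depends on $L$ but not on $t$, $\ep$ or $\bar\La$.

Let $t\in\caA$ with $\La(t)\ge2L$. Then $t\ge L^{-2}$ by Proposition \ref{p:eff}(b), so
\[
c\le\La^{-1}\|\pa P_{1/(2\La^2)}g(t)\|_\infty\le C\int_\R\varpi_L(|y|/\La)\,|y|e^{-y^2/2}\,dy .
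\]
The right side tends to $0$ as $\La\to\infty$. Thus $\La$ is bounded on $\caA$, and hence on $[0,\zeta]$, by a number depending only on $L$. Choosing $\bar\La$ larger than this number proves \eqref{goal} under \eqref{D}. The proof of Proposition \ref{p:apriori} is complete.

\section{Proof of Theorem \ref{t:global}}\label{s:pf1}

We return to \eqref{reg} with the constants $C_\ep$ of the local theory. Fix $t_1>0$ with $\bbP(2t_1<T_*)>0$, and $T_1>2t_1$. All statements below are on the event $\{t_1<T_*\}$, as $\ep\to0$.

Divide $[t_1,T_1]$ into $m\geq2T_1$ equal intervals. By (L2) there is $R_0$ such that $N_1^\beta(v^\ep(t_1))\le R_0$ outside an event of probability $1/m$. Apply Proposition \ref{p:apriori} on each interval in turn. At each stage we use the previous $R$ as the new $R_0$, and replace the initial value by $0$ where it exceeds that bound. We obtain $R$ with $\sup_{[t_1,T_1]}N_1^\beta(v^\ep)\le R$ outside an event of probability
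\[
1/m+mC_*(T_1/m)^2 .
\]
As $m$ is arbitrary, this supremum is bounded in probability.

It remains to control the spatial mean $\bar u^\ep$. By what we just proved and Proposition \ref{p:noise}, all times in $[t_1,T_1]$ are $\tau$-good outside an event of arbitrarily small probability, if the constant $\tau$ is small. Integrate \eqref{ito} with this $\tau$ over $\T$, and use \eqref{flow} and Lemma \ref{l:F}. This shows that
\[
\sup_{t_1\le t\le T_1}\big|\bar u^\ep(t)-\bar u^\ep(t_1)-(c_\ep-C_\ep)(t-t_1)\big|
\]
is bounded in probability. Taking $t=2t_1$ and using (L1), we see that the deterministic vector $c_\ep-C_\ep$ stays bounded. Since $X^\ep$ is bounded in probability in $C([0,T_1],C^\delta)$, so is $\sup_{[t_1,T_1]}\|u^\ep\|_{C^\delta}$.

By (L1) and Fatou's lemma along a subsequence, $\|u(t)\|_{C^\delta}$ is almost surely bounded for $t_1\le t<T_*\wedge T_1$. By (L3), $\bbP(t_1<T_*\le T_1)=0$. Now let $t_1\to0$ and $T_1\to\infty$. \qed

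\section{Proof of Theorem \ref{t:blow}}\label{s:pf2}

Let $\mathcal W=\chi\sigma W$. By It\^o's formula there are constants $a_\ep\in\C$ such that $Z^\ep=\exp(\chi(u^\ep)+a_\ep t)$ solves $dZ^\ep=\Delta Z^\ep dt+Z^\ep J\,d\mathcal W$. The solution of this linear equation converges in probability, locally uniformly, to the continuous solution of
\begin{equation}\label{she}
dZ=\Delta Z\,dt+Z\,d\mathcal W,\qquad Z(0)=e^{\chi(u_0)}.
\end{equation}
This is the standard approximation result for the stochastic heat equation, see \cite{BG}; its proof by moment bounds does not use that $Z$ is real. By (L1), $e^{a_\ep t}$ converges uniformly on a short interval, so $a_\ep$ has a limit $a$. Thus $Z=\exp(\chi(u)+at)$ has no zero before $T_*$.

By the Markov property it suffices to show the following: for every continuous $Z(0)=\phi\not\equiv0$, the solution of \eqref{she} has a zero in $[0,2]\times\T$ with probability at least $c$.

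\subsection{Reduction to regular data}
Normalize $\phi$ by $\int_0^1\|P_s\phi\|_2^2\,ds=1$. For $p\ge2$ let $m(t,x)=(\E|Z(t,x)|^p)^{2/p}$. The Burkholder--Davis--Gundy inequality and $H_t^2\le Ct^{-1/2}H_t$ give, for $t\le1$,
\[
m(t)\le2|P_t\phi|^2+C_p\int_0^t(t-s)^{-1/2}P_{t-s}m(s)\,ds .
\]
By iteration, the same bound holds with $m(s)$ replaced by $|P_s\phi|^2$ and a larger $C_p$. Split the integral at $s=\frac14$, and use $\|P_s\phi\|_\infty\le C$ for $s\ge\frac14$. This gives $m\le C_p$ on $[\frac12,1]\times\T$. Restarting at time $\frac12$, Kolmogorov's criterion yields $\E\|Z(1)\|_{C^{1/4}}^4\le C$. On the other hand, It\^o's isometry and $\E Z(s)=P_s\phi$ give
\[
\E\Big|\int_\T Z(1,x)\,dx\Big|^2\ge c\int_0^1\E\|Z(s)\|_2^2\,ds\ge c .
\]
By the inequalities of Paley--Zygmund and Chebyshev, with probability at least $c$ we have both $\|Z(1)\|_\infty\ge c$ and $\|Z(1)\|_{C^{1/4}}\le C$. After a translation and a multiplication by a constant, it remains to find a zero before time $1$ when $\phi(0)=1$ and $\|\phi\|_{C^{1/4}}\le C$.

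\subsection{Creating a zero}
The caloric function $\Psi_*=x+i(x^2+2t-2)$ vanishes only at $(t,x)=(1,0)$, and its Jacobian there is nonzero. It has a smooth logarithm off the ray $[1,\infty)\times\{0\}$. Let $\psi$ be smooth on $[0,2]\times\R$, equal to $1$ near $[1,2]\times\{0\}$, and zero for $t\le\frac12$ and for $|x|\ge1$. Put $\Psi=\exp(\psi\log\Psi_*)$, extended by $\Psi_*$ across the ray. Then $V=(\pa_t-\Delta)\Psi/\Psi$ is smooth and bounded, because its numerator vanishes near the only zero of $\Psi$. Also $\Psi=1$ for $t=0$ and for $|x|\ge1$.

For $\ell<\frac12$ let $V_\ell=\ell^{-2}V(t/\ell^2,x/\ell)$, and let $\tilde Z$ solve \eqref{she} with the additional drift $V_\ell\tilde Z$ and $\tilde Z(0)=\phi$. Then $\tilde Z(\ell^2t,\ell x)$ solves, on the circle of length $1/\ell$, the equation with potential $V$ and noise multiplied by $\ell^{1/2}$. Its initial value differs from $1$ by at most $C|\ell x|^{1/4}$. The function $\Psi$ solves the same equation without noise and with initial value $1$. For times up to $2$, the propagator of $\Delta+V$ is bounded by a constant times the heat kernel. The usual moment bounds and Kolmogorov's criterion therefore give
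\[
\E\sup_{t\le2,\,|x|\le1}|\tilde Z(\ell^2t,\ell x)-\Psi(t,x)|\le C\ell^{1/4}.
\]
The zero of $\Psi$ has degree $\pm1$. So for a fixed small $\ell$, independent of $\phi$, $\tilde Z$ has a zero before time $2\ell^2$ with probability at least $\frac12$.

Since $\chi\sigma$ is onto, $V_\ell=\chi\sigma h$ for a deterministic $h\in L^2([0,2\ell^2]\times\T,\R^n)$. By the Cameron--Martin theorem and the Cauchy--Schwarz inequality, $Z$ has such a zero with probability at least $\frac14e^{-\|h\|_2^2}$. \qed

\section{Proof of Proposition \ref{p:noise}}\label{s:prob}

The bound on $N_1^\alpha(X)$ is standard. To estimate $\mathfrak z_r$, note that $N_r^\alpha(e^{2\pi ilx})\le C(|l|\sqrt r)^{5/8}$. By \eqref{b} and translation invariance, $b_r$ maps the modes $l,l'$ to the mode $l+l'$, with a coefficient bounded by $Cr^{-7/8}|ll'|^{5/8}$. Since $\E|\hat X(t,l)|^2\le Cl^{-2}$, Wick's theorem gives
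\[
\E|\hat{\mathfrak z}_r(t,k)|^2\le Cr^{-7/4}\sum_{l+l'=k,\ ll'\ne0}|ll'|^{-3/4}\le Cr^{-7/4}(1+|k|)^{-1/2}.
\]
We also have $\E|\hat X(t,l)-\hat X(t',l)|^2\le Cl^{-2}(l^2|t-t'|)^{1/100}$. So time increments of $\hat{\mathfrak z}_r$ obey the same bound with an extra factor $((1+k^2)|t-t'|)^{1/100}$. Different modes of $\mathfrak z_r$ are uncorrelated, and $\mathfrak z_r$ lies in the second Wiener chaos. By hypercontractivity, Besov embedding and Kolmogorov's criterion,
\[
A(r)=r^{7/8}\sup_{t\le1}\|\mathfrak z_r(t)\|_{C^{-3/10}}
\]
has all moments bounded uniformly in $r$ and $\ep$. For $i=0,1$, H\"older's inequality gives
\[
\|\pa^i\Theta_s(t)\|_\infty\le C\int_0^s(s-r)^{-\frac3{20}-\frac i2}r^{-\frac78}A(r)\,dr\le Cs^{-\frac3{40}-\frac i2}\|A\|_{L^{20}(0,1)} .
\]
As $\frac3{40}<\frac1{10}$, the moment bound on $\sup_t\caR$ follows. In particular the first bound in \eqref{event} holds with high probability.

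At $\tau$-good times, $\|S_s(u)-P_s\|\le C(s/\tau)^{1/5}$ by \eqref{flow}. Also $\|\pa P_sh\|_\infty\le Cs^{-3/10}\|h\|_{C^{2/5}}$. By \eqref{conv}, the second bound in \eqref{event} fails for a given pair $(s,\tau)$ with probability at most $C_ps^{p/30}$. The sum over dyadic $s\le\tau\le\tau_0$ is $o(1)$. \qed

\appendix

\section{Proof of Lemma \ref{l:pers}}\label{a:pers}

All times in $[t',t'']$ are $\tau$-good. Let $\mathsf d=v(t'')-P_{t''-t'}v(t')$. For dyadic $s\le\tau$ put $\rho_s=\Phi_su-P_su$, so that $\Phi_su-P_sX=P_sv+\rho_s$. Use \eqref{ito} with the constant cutoff $s$ and subtract the equation for $P_sX$. Up to a constant in $x$,
\begin{equation}\label{duh}
\begin{split}
P_s\mathsf d={}&P_{t''-t'}\rho_s(t')-\rho_s(t'')+\int_{t'}^{t''}P_{t''-t}\big[Q(\pa\Phi_su)+F_s(u)-c_\ep\big]dt\\
&+\int_{t'}^{t''}P_{t''-t}(S_s(u)-P_s)\sigma J\,dW .
\end{split}
\end{equation}
Applying $\pa P_s$ to the last term gives $I_{s,\tau}(t'')-P_{t''-t'}I_{s,\tau}(t')$. Almost surely this holds for all intervals of good times at once: apply It\^o's formula from each rational time until $N_s^\alpha(u)$ reaches $3\eta_0$, and use continuity.

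Let $\varepsilon_s=(\eta^2+o(1))(s/\tau)^{1/3}$. We have $N_s^\alpha(u)\le(2\eta+o(1))(s/\tau)^{1/5}$. So \eqref{flow}, Lemma \ref{l:F} and \eqref{event} give
\[
\|\rho_s\|_\infty+s\|Q(\pa\Phi_su)+F_s(u)-c_\ep\|_\infty+s^{1/2}\|I_{s,\tau}\|_\infty\le C\varepsilon_s .
\]
Apply $\pa^3P_{2s}$ to \eqref{duh}. Since $\int_0^\infty(s+t)^{-3/2}dt=2s^{-1/2}$, we get $\|\pa^3P_{3s}\mathsf d\|_\infty\le Cs^{-3/2}\varepsilon_s$. By monotonicity in $r$, $\|\pa^3P_r\mathsf d\|_\infty\le Cr^{-3/2}\varepsilon_r$ for all $r\le3\tau$. Next apply $\pa P_{2\tau}$ to \eqref{duh} with $s=\tau$. Since $t''-t'\le4\tau$, we get $\|\pa P_{3\tau}\mathsf d\|_\infty\le C\tau^{-1/2}\varepsilon_\tau$. For every $s\le\tau$ it follows that
\[
\|\pa P_s\mathsf d\|_\infty\le\|\pa P_{3\tau}\mathsf d\|_\infty+\int_s^{3\tau}\|\pa^3P_r\mathsf d\|_\infty\,dr\le Cs^{-1/2}\varepsilon_s .
\]
This is the claim. \qed

\section{Proof of Lemma \ref{l:Z}}\label{a:Z}

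For $x\in\T$ and $r\ge1/k$, let $\rho(y)=(1+|y-x|/r)^{-1}$, where $|\cdot|$ is the distance on $\T$. Put
\[
\se=\se_x=\|\rho Z_k\|_2^2,\qquad\bar r=\min(r,1),\qquad d_k(\la)=\min(1,\la/k).
\]
The modes of $Z_k$ satisfy $k/4\le|l|\le4k$, and $\se_x$ is comparable to $\se_{x'}$ when $|x-x'|\le\bar r$. Hence
\begin{equation}\label{bern}
|Z_k(x)|^2\le Ck\,\se_x,\qquad\|Z_k\|_2^2\le\frac C{\bar r}\int\se_x\,dx,\qquad\|Z_k\|_4^4\le\frac{Ck}{\bar r}\int\se_x^2\,dx .
\end{equation}

On these modes $\Delta$ agrees with a multiplier $-k^2(1+m(l/k))$, where $m\in C_c^\infty(\R)$ and $m\ge0$. We use this multiplier in \eqref{Z}, and write
\[
\tilde\pi_kA\tilde\pi_k=\tilde\pi_kB_{\pa\varphi}(\pa\tilde\pi_k)+(\pa\tilde\pi_k)B_{\pa\varphi}\tilde\pi_k .
\]
Since $|\rho(y)/\rho(y')-1|\le|y-y'|/r$, conjugation by $\rho$ changes any multiplier $m'(l/k)$ with $m'\in C_c^\infty$ by at most $C/(kr)$ in operator norm. It thus changes the drift operator of \eqref{Z} by at most $C(k+\La)/r$. The operator $\tilde\pi_kA\tilde\pi_k$ is skew. The bounds on $\Sigma$ and $\pa\Sigma$ give the Hilbert--Schmidt estimate
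\[
\|\rho\tilde\pi_k\Sigma\|_{HS}^2\le\mathsf b(\La):=Ck\bar r\,d_k(\La)^2 .
\]
By It\^o's formula there are a constant $C_1\ge1$ and a martingale $\mathsf m$ with
\begin{equation}\label{local}
\begin{gathered}
d\se\le\big[-k^2-\gamma+C_1(k+\La)/r\big]\se\,dt+\mathsf b(\La)\,dt+d\mathsf m,\\
d\langle\mathsf m\rangle\le4\mathsf b(\La)\,\se\,dt .
\end{gathered}
\end{equation}

\medskip
\noindent(a) Take $r=2C_1\max(L^{-1/8},1/k)$. The bracket in \eqref{local} is then at most $-\nu$, where $\nu=(k^2+L)/2$. Since $\La\le L^3$, the process $y=\nu\se/\mathsf b(L^3)$ has drift at most $\nu(1-y)$ and quadratic variation at most $4\nu y\,dt$. It\^o's formula for $y^p$ gives $\E y^p\le C_p$, and then $\E\sup_{t\le1}y^p\le C_p\nu$. Take a union bound over $k$ and over a grid of $Ck$ points $x$. With high probability, $y\le C\nu^{1/100}$ for all $k$, $x$ and $t\le1$. We have $k/\nu\le L^{-1/2}$ and $k^2\bar r/\nu\le CL^{-1/8}$, so \eqref{bern} gives
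\[
\|Z_k\|_\infty\le CL^{-1/16}\nu^{1/200}d_k(L^3),\qquad\|Z_k\|_2\le CL^{-1/4}\nu^{1/200}d_k(L^3).
\]
As $\sum_k\nu^{1/200}d_k(L^3)\le CL^{3/100}$, part (a) follows.

For fixed $\ep$, every $\|\pa^j\Sigma\|$ is almost surely bounded on $[0,\zeta]$. After stopping, the same argument therefore applies with $d_k$ replaced by a constant times $k^{-j}$. So the series for $Y$ converges with all its $x$-derivatives, uniformly in $t$. This justifies the computation in Section \ref{s:S}.

\medskip
\noindent(b) Fix a dyadic $\la\ge L$ and take $r=8C_1(k+\la)/k^2$. Put $\mu=1+\La^2/\la^2$ and $y=k^2\se/\mathsf b(\la)$. By \eqref{local}, $y$ has drift at most $k^2[(-1+\mu/8)y+\mu]$ and quadratic variation at most $4k^2\mu y\,dt$. If the constant $K_p$ is large, $U=(K_p+y)^p$ therefore has drift at most
\[
pk^2\Big[\Big(-\frac14+\frac{\mu-2}8\Big)U+C_p\Big].
\]
Let $G(t)=\sup_{s\le t}\int_s^tpk^2(\mu-2)/8$. This process is nonnegative, adapted and Lipschitz, and $\dot G\ge pk^2(\mu-2)/8$. Hence $e^{-G}U$ has drift at most $pk^2(C_p-\frac14e^{-G}U)$, and $\E\,e^{-G}U\le C_p$. Moreover $G(t)=0$ when $\La_*(t)\le\la$. So all moments of $y\one_{\{\La_*\le\la\}}$ are bounded. By \eqref{bern} and Minkowski's inequality,
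\[
\big(\E\,\caZ^p\one_{\{\La_*\le\la\}}\big)^{1/p}\le C_p\sum_k\big(k(k+\la)\big)^{1/4}d_k(\la)\le C_p\la^{1/2}.
\]
Put $y_\la=\la^{-2}\caZ^4\one_{\{\La_*\le\la\}}$ and $\caN=\sum_{\la\ge L}(L/\la)^2y_\la^3$. Then $\E\,\caN^2\le C$. For the smallest dyadic $\la\ge\La_*$, Young's inequality gives
\[
\caZ^4=\la^2y_\la\le L^{-2}\la^4+L^4\la^{-2}y_\la^3\le16L^{-2}\La_*^4+L^2\caN .
\]
This proves (b). \qed

\begin{thebibliography}{99}

\bibitem{H} M. Hairer: A theory of regularity structures. Invent. Math. 198, 269--504 (2014)

\bibitem{GIP} M. Gubinelli, P. Imkeller and N. Perkowski: Paracontrolled distributions and singular PDEs. Forum Math. Pi 3 (2015)

\bibitem{K} A. Kupiainen: Renormalization group and stochastic PDEs. Ann. Henri Poincar\'e 17, 497--535 (2016)

\bibitem{Du} P. Duch: Flow equation approach to singular stochastic PDEs. ArXiv: 2109.11380 (2021)

\bibitem{Sp} H. Spohn: Nonlinear fluctuating hydrodynamics for anharmonic chains. J. Stat. Phys. 154, 1191--1227 (2014)

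\bibitem{EK} D. Erta\c s and M. Kardar: Dynamic roughening of directed lines. Phys. Rev. Lett. 69, 929--932 (1992)

\bibitem{KM} A. Kupiainen and M. Marcozzi: Renormalization of generalized KPZ equation. J. Stat. Phys. 166, 876--902 (2017)

\bibitem{Hkpz} M. Hairer: Solving the KPZ equation. Ann. Math. 178, 559--664 (2013)

\bibitem{FH} T. Funaki and M. Hoshino: A coupled KPZ equation, its two types of approximations and existence of global solutions. J. Funct. Anal. 273, 1165--1204 (2017). ArXiv: 1611.00498

\bibitem{HM} M. Hairer and J. Mattingly: The strong Feller property for singular stochastic PDEs. Ann. Inst. H. Poincar\'e Probab. Statist. 54, 1314--1340 (2018)

\bibitem{FFSV} B. Fu, T. Funaki, S. Sethuraman and S. Venkataramani: Coupled KPZ equations and their decoupleability. ArXiv: 2508.04637 (2025)

\bibitem{GP} M. Gubinelli and N. Perkowski: KPZ reloaded. Comm. Math. Phys. 349, 165--269 (2017)

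\bibitem{ZZZ} X. Zhang, R. Zhu and X. Zhu: Singular HJB equations with applications to KPZ on the real line. Probab. Theory Related Fields 183, 789--869 (2022)

\bibitem{Ji} X. Ji: A priori estimates for singular fractional stochastic Burgers equations. ArXiv: 2608.29726 (2026)

\bibitem{SS} J. Sauer and R. Steele: Pathwise global-in-time existence for the generalised KPZ equation in the full subcritical regime. ArXiv: 2609.09096 (2026)

\bibitem{HHJM} A. Hudde, M. Hutzenthaler, A. Jentzen and S. Mazzonetto: On the It\^o--Alekseev--Gr\"obner formula for stochastic differential equations. Ann. Inst. H. Poincar\'e Probab. Statist. 60 (2024)

\bibitem{HR} M. Hairer and T. Rosati: Global existence for perturbations of the 2D stochastic Navier--Stokes equations with space-time white noise. Ann. PDE 10 (2024)

\bibitem{ScSh} D. Schaeffer and M. Shearer: The classification of $2\times2$ systems of non-strictly hyperbolic conservation laws, with application to oil recovery. Comm. Pure Appl. Math. 40, 141--178 (1987)

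\bibitem{BF} A. Bensoussan and J. Frehse: Smooth solutions of systems of quasilinear parabolic equations. ESAIM Control Optim. Calc. Var. 8, 169--193 (2002)

\bibitem{XZ} H. Xing and G. \v Zitkovi\'c: A class of globally solvable Markovian quadratic BSDE systems and applications. Ann. Probab. 46, 491--550 (2018)

\bibitem{PS} P. Pol\'a\v cik and V. \v Sver\'ak: Zeros of complex caloric functions and singularities of complex viscous Burgers equation. J. Reine Angew. Math. 616, 205--217 (2008)

\bibitem{Ge} F. W. Gehring: The $L^p$-integrability of the partial derivatives of a quasiconformal mapping. Acta Math. 130, 265--277 (1973)

\bibitem{BG} L. Bertini and G. Giacomin: Stochastic Burgers and KPZ equations from particle systems. Comm. Math. Phys. 183, 571--607 (1997)

\end{thebibliography}
\end{document}
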